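\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathabx}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tn}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\es}{\eta_{\mathrm{small}}}
\newcommand{\eb}{\eta_{\mathrm{big}}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
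\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Projections without exceptional directions]{Projections of planar self-similar sets and measures without exceptional directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a finite family of planar similitudes $z\mapsto\lambda_jz+t_j$ with algebraic linear parts $\lambda_j$. The maps may overlap and have different contraction ratios. Suppose that the rotations generate a group of rank at least three, or of rank two with non-zero mean rotation. We prove that if the self-similar measure has Hausdorff dimension greater than $1$, then every one of its orthogonal projections is absolutely continuous. For self-similar sets of dimension greater than $1$, a single irrational rotation suffices: every projection has positive length, unless the numbers $1/\lambda_j$ are pairwise multiplicatively dependent complex Pisot or Salem numbers. This exception cannot be omitted.
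\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
By Marstrand's theorem, a planar measure of dimension greater than one has absolutely continuous projections in almost all directions. This paper removes the word ``almost'' for a large, explicit class of self-similar measures and sets. It continues the work of Shmerkin and Solomyak \cite{SS}, K\"aenm\"aki and Orponen \cite{KO}, Rapaport \cite{Ra1,Ra2}, and Jin and Sahlsten \cite{JS2}.

\subsection{Statement of the main results}
We identify $\R^2$ with $\C$, and write the orthogonal projections as $\pi_e(z):=\re(ez)$, $e\in S^1$. For $z\neq0$, let $\ang z:=z/\bar z$.

\begin{definition}[Setting of the main results]\label{setting}
Let
\[
\Psi=(\psi_1,\ldots,\psi_m)=(\lambda_1z+t_1,\ldots,\lambda_mz+t_m),
\]
where $t_j\in\C$, and the $\lambda_j\in\C$ are \textbf{algebraic} numbers with $0<|\lambda_j|<1$. Let $K=\bigcup_j\psi_j(K)$ be the self-similar set, and let $\mu=\sum_jp_j\psi_{j\sharp}\mu$ be the self-similar measure with positive weights $\mathbf p=(p_1,\ldots,p_m)$.

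Let $\Gamma$ be the multiplicative group generated by the $\lambda_j$, and $G$ the one generated by the $\ang{\lambda_j}$. The \emph{rotation rank} $\rho$ is the rank of $G$. In other words, it is the dimension over $\Q$ of the span of the angles $\arg\lambda_j$ in $\R/\pi\Q$. Modulo torsion, $G$ is isomorphic to $\Z^\rho$, and $\ang{\lambda_j}$ corresponds to a vector $\mathbf x_j$. The \emph{mean rotation} is $\sum_jp_j\mathbf x_j\in\R^\rho$.
\end{definition}

No separation condition is imposed. Our first result concerns measures.

\begin{thm}\label{mainMeasure}
Assume that $\rho\geq3$, or that $\rho=2$ and the mean rotation is non-zero. If $\Hd\mu>1$, then $\pi_{e\sharp}\mu\ll\calL^1$ for every $e\in S^1$. The density depends continuously on $e$ in the $L^1$ norm.
\end{thm}

For instance, the hypothesis on the rotations holds for all weights if the numbers $\lambda_j/|\lambda_j|$ take exactly the values $(3+4i)/5$ and $(5+12i)/13$.

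For sets, we can treat every $\rho\geq1$. We say that $\Psi$ is of \emph{Pisot--Salem type} if $\Gamma$ has rank one, and each $1/\lambda_j$ is an algebraic integer whose conjugates, other than $1/\lambda_j$ and $1/\bar\lambda_j$, have modulus at most one.

\begin{thm}\label{mainSet}
Assume that $\rho\geq1$ and $\Hd K>1$.
\begin{itemize}
\item[(a)] If $\Psi$ is not of Pisot--Salem type, then $\calL^1(\pi_e(K))>0$ for every $e\in S^1$.
\item[(b)] If the $t_j$ are algebraic, then $\calL^1(\pi_e(K))>0$ for every algebraic $e\in S^1$, even if $\Psi$ is of Pisot--Salem type.
\end{itemize}
\end{thm}

The proof also gives a statement about homogeneous measures.

\begin{thm}\label{mainHom}
Assume that $\lambda_1=\cdots=\lambda_m$, that $\rho=1$, and that $\mu$ has finite $t$-energy for some $t>1$. Then $\pi_{e\sharp}\mu$ has a density in $L^2$ in both situations \textup{(a)} and \textup{(b)} of Theorem \ref{mainSet}.
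\end{thm}

\subsection{Comparison to previous work}
If $\rho\geq1$, then all projections of $K$ and $\mu$ have the expected \emph{dimension} \cite{PS,HS,FJ}. Results on length and absolute continuity have mostly come with an exceptional set. Shmerkin and Solomyak \cite{SS} showed that the exceptional directions have Hausdorff dimension zero for self-similar sets, and for strongly separated homogeneous measures. K\"aenm\"aki and Orponen \cite{KO} did the same for non-homogeneous measures without rotations, under exponential separation. They asked if the assumption $\Hd\mu>1$ alone might suffice. Theorem \ref{mainMeasure} has this form for systems with rotations, and its exceptional set is empty.

Rapaport \cite{Ra1} showed that an irrational rotation does not by itself rule out singular projections. He later obtained all directions for strongly separated homogeneous systems \cite{Ra2}, provided that the common linear part avoids an unspecified set of dimension zero. Theorems for all directions are also known for non-linear planar systems \cite{ARW}, and for self-similar systems with dense rotations in $\R^d$, $d\geq3$ \cite{JS1}. These rely on mixing estimates which fail for the abelian group of planar rotations.

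The closest earlier result is due to Jin and Sahlsten \cite{JS2}. Suppose that the angles satisfy a simultaneous Diophantine condition with exponent $\tau$. They prove that all projections of $\mu$ are absolutely continuous if $\mu$ has finite $(1+2\tau)$-energy, and that all projections of $K$ have positive length if $\Hd K>1+2\tau$. Dirichlet's theorem gives $\tau\geq1/\rho$, so their hypotheses force $\rho\geq3$ and dimension at least $1+2/\rho$. Our theorems reach the sharp threshold $1$ and include the ranks $1$ and $2$. On the other hand, \cite{JS2} does not need algebraic linear parts.

We add two remarks on the assumptions.

\begin{remark}
The exception in Theorem \ref{mainSet}(a) cannot be omitted. The following example is in the spirit of \cite{NPS,Ra1}. Let $\theta$ be a large Gaussian integer with $\arg\theta\notin\pi\Q$, and take the maps $z\mapsto(z+a)/\theta$ with $a\in\Z[i]$, $|a|\leq|\theta|/10$. Then $K\subset B(0,1/5)$, the system is strongly separated, and $\Hd K>1$. For $e$ in a neighbourhood of $\theta^n/|\theta|^n$, we have
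\[
\pi_e(K)\subset|\theta|^{-n}(\Z+[-\tfrac14,\tfrac14]).
\]
For a dense $G_\delta$-set of directions this holds for infinitely many $n$. Then $\calL^1(\pi_e(K))=0$ by the Lebesgue density theorem.
\end{remark}

\begin{remark}
We prove nothing for transcendental $\lambda_j$. For measures, we also leave open the non-homogeneous case with $\rho=1$, and the case $\rho=2$ with zero mean rotation.
\end{remark}

\subsection{Outline of the proofs}
As in \cite{GSSY,SSS,KO}, we write $\mu$ as an average of infinite convolutions. Following Shmerkin \cite{Sh}, we split each convolution into a big part, which carries the dimension, and a small part, which provides Fourier decay. Shmerkin's argument requires power decay, which may fail here. We have to work with decay only slightly faster than every power of $\log|\xi|$, and valid only in most directions.

In Section \ref{s:digits}, we expand each frequency in digits, so that non-zero digits produce Fourier decay. Baker's theorem prevents long gaps between non-zero digits, as in the work of Stewart \cite{St}. For Theorem \ref{mainMeasure}, the main new point is that a frequency can have few non-zero digits only if the random walk on $\Gamma$ passes through many prescribed small sets. This follows from the theory of unit equations. The walk on $G$ then avoids the few remaining bad directions. To pass between scales, we use the dilation invariance of the $L^1$ norm, as in \cite{ARW,JS1}.

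If $\rho=1$, the bad directions cannot be avoided. We count them with interpolation determinants \cite{BP,La} in Appendix \ref{appendix}. In Section \ref{s:rankOne}, we remove their effect with an inequality of Pl\"unnecke type and a clustering argument similar to the one in \cite{BH}.

We write $C,c>0$ for constants which may change from line to line. They may depend on $\Psi$ and on the model fixed below, but not on $e$, $\omega$ or the scales. The notation $\lesssim$ and $\sim$ has the same meaning. Statements involving the integer $\ell$ are asserted for $\ell$ large enough.

\section{A model of random measures}\label{s:model}

From now on, $\rho\geq1$ and $K$ is not a point. We may assume that $\psi_1$ and $\psi_2$ have different fixed points. After conjugating by a map $z\mapsto az$, we then have
\begin{equation}\label{comm}
\psi_1\circ\psi_2-\psi_2\circ\psi_1\equiv1.
\end{equation}
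If the $t_j$ are algebraic, so is $a$, and algebraic directions remain algebraic. For a word $\bw$, let $\psi_\bw$ be the corresponding composition and $\lambda_\bw$ its linear part. The number field $F:=\Q(\lambda_1,\ldots,\lambda_m)$ is not real. We fix a basis $B$ of $F$ over $\Q$ which consists of numbers $\lambda_\bw$. For a measure $\nu$ on $\C$, let $\hat\nu(\zeta):=\int\exp(-2\pi i\re(\zeta z))\,d\nu(z)$. The Fourier transform of $\pi_{e\sharp}\nu$ is then $\xi\mapsto\hat\nu(\xi e)$.

\subsection{The abstract model}
A \emph{model} is a finite set of \emph{types} $\tau$, each with a positive probability. Every type has a number $\lambda(\tau)$, which is a non-empty product of at most $s$ of the $\lambda_j$. It also has two finitely supported probability measures $\es(\tau)$ and $\eb(\tau)$ on $\C$. Let $\lambda_{\min}$ and $\lambda_{\max}$ be the extreme values of $|\lambda(\tau)|$. For a sequence $\omega=(\omega_0,\omega_1,\ldots)$ of types, put
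\[
\Lambda_n:=\lambda(\omega_0)\cdots\lambda(\omega_{n-1}),\qquad
\eb^\omega:=\Asterisk_{n\geq0}\Lambda_{n\sharp}\eb(\omega_n).
\]
Define $\es^\omega$ similarly, and let $\eta^\omega:=\es^\omega*\eb^\omega$. Under $\tn$, the $\omega_n$ are independent random types.

The type $\tau$ is \emph{active} if, for each $v\in B$, the measure $\es(\tau)$ has two atoms with difference $v$. The model is \emph{supercritical} if $\eb^\omega$ almost surely has finite $1$-energy.

Here is how these properties will be checked. Call a word \emph{rich} if it contains every letter sufficiently many times, depending on $B$. For $v=\lambda_\bv\in B$, a rich word has rearrangements $\bv12\bw$ and $\bv21\bw$, whose translations differ by $v$ according to \eqref{comm}. So $\tau$ is active if, up to a translation, $\es(\tau)$ charges $\psi_\bu(0)$ for all rearrangements $\bu$ of a rich word.

Next, suppose that all atoms of the measures $\eb(\tau)$ have the form $\lambda_\bu\psi_\bw(0)$. Then $\eb^\omega$ is supported in a disc $B(0,R_0)$ depending only on $\Psi$. Call $\tau$ \emph{separated} if the atoms of $\eb(\tau)$ are also $(2R_0+3)|\lambda(\tau)|$-separated, and let $\mathfrak m(\tau)$ be their largest mass. If all types are separated, then
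\[
\eb^\omega(B(z,|\Lambda_n|))\leq\mathfrak m(\omega_0)\cdots\mathfrak m(\omega_{n-1}),\qquad z\in\C.
\]
Suppose in addition that
\begin{equation}\label{super}
\E\log\mathfrak m(\omega_0)<\E\log|\lambda(\omega_0)|.
\end{equation}
By the law of large numbers, $\eb^\omega$ is then almost surely a Frostman measure with a fixed exponent greater than one. In particular, the model is supercritical.

\subsection{Disintegration of self-similar measures}
We refine the construction of \cite{GSSY} in order to allow overlaps.

\begin{proposition}\label{disint}
Let $\Hd\mu>1$ and $\epsilon>0$. There is a supercritical model such that $\mu=\E\eta^\omega$, the number $\lambda(\omega_0)$ is the linear part of a $\mathbf p$-random word of length $s$, and $\omega_0$ is active with probability at least $1-\epsilon$.
\end{proposition}

\begin{proof}
Let $\bu,\bw$ be independent $\mathbf p$-random words of lengths $s_0,s_1$, and let $s=s_0+s_1$. Fix $s_0$ so that $\bu$ is rich with probability at least $1-\epsilon$. We will take $s_1$ large.

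Let $Q$ be the square containing $\psi_\bw(0)$ in the grid of mesh $|\lambda_\bw|$. Let $P$ be the probability of the value taken by $(\lambda_\bw,Q)$. Extend $\bw$ to an infinite random word, coding a point $x$ with law $\mu$. Then $P\leq\mu(B(x,C|\lambda_\bw|))$. By Fatou's lemma and the law of large numbers,
\[
\E\log(1/P)\geq(\Hd\mu-o(1))\,\E\log(1/|\lambda_\bw|),\qquad s_1\to\infty.
\]
Let $Z$ record $\lambda_\bw$, the integer part of $\log_2(1/P)$, and the position of $Q$ in its grid modulo $\lceil2R_0+4\rceil$. Then $Z$ takes at most $s_1^C$ values. Given $Z$, the square $Q$ is uniformly distributed, up to a factor $2$, on a family of $N(Z)$ squares. Hence
\[
\E\log N(Z)\geq H(Q\mid Z)\geq\E\log(1/P)-C\log s_1.
\]
Given $Z$, choose independently for each of these squares a word $\bw_Q$, with the conditional law of $\bw$ given $(Z,Q)$.

The type $\tau$ records the letter counts of $\bu$, the value of $Z$, and the words $\bw_Q$. Let $\lambda(\tau):=\lambda_\bu\lambda_\bw$. Let $\es(\tau)$ be the law of $\psi_\bu(0)$ given the letter counts, and let $\eb(\tau)$ give mass $\tn(Q\mid Z)$ to $\lambda_\bu\psi_{\bw_Q}(0)$. Choosing first $\tau$, and then $t$ with law $\es(\tau)*\eb(\tau)$, produces a map $\lambda(\tau)z+t$ with the law of $\psi_{\bu\bw}$. Thus $\mu=\E\eta^\omega$. All types are separated, and $\mathfrak m(\tau)\leq2/N(Z)$. So \eqref{super} holds for large $s_1$.
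\end{proof}

\subsection{$L^2$ norms at finite scales}
Fix a model, a direction $e$, and a sequence $\omega$. We refer to the indices $n\geq0$ as \emph{times}, and to integer intervals $[a,b)$ as \emph{windows}. For $\beta\geq0$, let $\Pi^\beta_{a,b}$ be the compound Poisson probability measure on $\R$ with
\[
\widehat{\Pi}^\beta_{a,b}(\xi)=\exp\Big(-4\beta\sum_{\substack{a\leq n<b\\ \omega_n\text{ active}}}\sum_{v\in B}\sin^2(\pi\xi\re(e\Lambda_nv))\Big).
\]
Let
\[
\nu^\beta_{a,b}:=\Pi^\beta_{a,b}*\pi_{e\sharp}\Big(\Asterisk_{a\leq n<b}\Lambda_{n\sharp}\eb(\omega_n)\Big).
\]
If $\tau$ is active, the Fourier transform of $\es(\tau)$ at $\zeta$ has modulus at most $1-c\sin^2(\pi\re(\zeta v))$ for each $v\in B$. So there is $\beta_*\in(0,1)$ such that
\begin{equation}\label{dom}
|\hat\eta^\omega(\xi e)|\leq|\hat\nu^{\beta_*}_{0,n}(\xi)|\cdot\widehat\Pi^{\beta_*}_{0,n}(\xi),\qquad n\geq0.
\end{equation}

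For a finite positive measure $\sigma$ on $\R$, put
\[
\|\sigma\|_n^2:=\int_{|\xi\Lambda_n|\leq1}|\hat\sigma(\xi)|^2\,d\xi\sim|\Lambda_n|^{-1}\sum_J\sigma(J)^2,
\]
where $J$ runs over a grid of mesh $|\Lambda_n|$. By this standard equivalence, $\|\sigma\|_n$ changes by a bounded factor if we replace $|\Lambda_n|$ by a comparable number, or move the mass of $\sigma$ by distances $\lesssim|\Lambda_n|$. Let $A_n:=\{\xi:|\Lambda_n|^{-1}<|\xi|\leq|\Lambda_{n+1}|^{-1}\}$. With suprema over non-zero finite positive measures, define
\begin{gather*}
W_\beta(a,b):=\sup_\sigma\frac{\|\sigma*\nu^\beta_{a,b}\|_b}{\|\sigma\|_a},\qquad
w_\beta(a,b):=\max_{a\leq n\leq b}\log W_\beta(a,n),\\
E_\beta(n,r):=\min_{\max\{0,n-r\}\leq a\leq n}\ \sup_\sigma\frac{\|\hat\sigma\cdot\hat\nu^\beta_{a,n}\|_{L^2(A_n)}}{\|\sigma\|_a}.
\end{gather*}
These quantities are non-increasing in $\beta$, and $E_\beta(n,r)$ is non-increasing in $r$. Also $E_\beta\leq C$ and $0\leq w_\beta(a,b)\leq C(b-a)$. Directly from the definitions, $W_\beta$ is submultiplicative and $w_\beta$ is subadditive over adjacent windows. Moreover,
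\begin{equation}\label{increment}
w_\beta(a,b')\leq w_\beta(a,b)+\sum_{b\leq n<b'}E_\beta(n,b-a),\qquad a\leq b\leq b'.
\end{equation}
Indeed, splitting off the annulus $A_n$ gives
\[
W_\beta(a,n+1)\leq W_\beta(a,n)+E_\beta(n,n-a)\exp(w_\beta(a,n)),
\]
so that $w_\beta(a,n+1)\leq w_\beta(a,n)+E_\beta(n,n-a)$.

The dimension assumption enters only through the next lemma. Its proof follows the idea of \cite{NPS,GSSY}.

\begin{lemma}\label{subexp}
Suppose that the model is supercritical, and some $\ang{\lambda(\tau)}$ is not a root of unity. Then $\sup_e\E w_0(0,n)=o(n)$.
\end{lemma}

\begin{proof}
For almost every $(e,\omega)$, the measure $\pi_{e\sharp}\eb^\omega$ has a density $f\in L^2$, see \cite[Theorem 9.7]{Ma}. It is supported in a fixed interval. Cutting $\sigma$ into unit intervals, we get
\[
\|\sigma*\nu^0_{0,n}\|_n\lesssim\|\sigma*f\|_2\lesssim\|\sigma\|_0\|f\|_2.
\]
So $w_0(0,n)$ is bounded in $n$, and $\int\E w_0(0,n)\,de=o(n)$ by dominated convergence. Changing $e$ by at most $\lambda_{\min}^n$ changes $w_0(0,n)$ by $O(1)$. Given $\epsilon>0$, we can therefore find $n_0$ and a continuous function $\phi(e)\geq\E w_0(0,n_0)$ with mean at most $\epsilon n_0$.

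Let $e_n:=e\Lambda_n/|\Lambda_n|$. By scaling and subadditivity, $\E w_0(0,Jn_0)\leq\sum_{j<J}\E\phi(e_{jn_0})$. After division by $J$, this sum converges uniformly in $e$ to the mean of $\phi$. It suffices to check this for characters, where it follows from the second assumption.
\end{proof}

\section{Digit expansions of frequencies}\label{s:digits}

We write $h$ for the absolute logarithmic Weil height, and use its basic properties from \cite[Chapter 1]{BG}. In particular, Liouville's inequality says that a non-zero element $u$ of a field of degree $D$ has absolute value at least $\exp(-Dh(u))$ at every place. We need Baker's theorem in the following form.

\begin{thm}[{\cite{BW}}]\label{baker}
Let $\alpha_1,\ldots,\alpha_m$ be non-zero elements of a number field. There is $C$ with the following property. If $u\neq0$ lies in this field, $N\geq2$, and $a_j$ are integers with $|a_j|\leq N$, then $|u\alpha_1^{a_1}\cdots\alpha_m^{a_m}-1|$ is zero or at least $N^{-C(1+h(u))}$.
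\end{thm}

The expansion below is a form of the classical argument of Pisot, Erd\H{o}s and Kahane; see \cite{VY} for a related use in the non-homogeneous setting. Write $F\otimes\R=\C\times F_1$, where the first factor is the given embedding of $F$. For $z\in\C$ and $v\in F$, the trace of $(z/2,0)v$ equals $\re(zv)$. Let $\mathfrak L\subset F$ be the lattice dual to $B$ under the trace. Rounding the numbers $\re(zv)$, $v\in B$, to nearest integers defines $y(z)\in\mathfrak L$ with
\begin{equation}\label{round}
|y(z)-(z/2,0)|\lesssim\max_{v\in B}\dist(\re(zv),\Z).
\end{equation}
Given $\zeta\in\C$ and $\omega$, define
\[
y_n:=y(\zeta\Lambda_n),\qquad Y_n:=y_n/\Lambda_n,\qquad d_n:=y_n-y_{n+1}/\lambda(\omega_n).
\]
We call the $d_n$ the \emph{digits} of $\zeta$. Fix a positive integer $q$ with $q\lambda_j^{-1}\mathfrak L\subset\mathfrak L$ for all $j$. Then $d_n\in q^{-s}\mathfrak L$, and the main terms in \eqref{round} cancel in $d_n$. Hence the digits lie in a finite set $\calD\ni0$ with
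\begin{equation}\label{alphabet}
|\calD|\leq\exp(C_0s).
\end{equation}
Here and below, $C_0$ is a large constant depending \textbf{only on $\Psi$}.

Call $n$ \emph{loud} if $\dist(\re(\zeta\Lambda_nv),\Z)\geq\epsilon_0$ for some $v\in B$. By \eqref{round}, we can fix $\epsilon_0\in(0,1/2)$, depending on the model, so that
\begin{equation}\label{loud}
d_n\neq0\quad\Longrightarrow\quad n\text{ or }n+1\text{ is loud}.
\end{equation}
For $\zeta=\xi e$, every loud time in $[a,b)$ with an active type contributes a factor at most $\exp(-c\beta)$ to $\widehat\Pi^\beta_{a,b}(\xi)$.

Let $C_*:=2/\lambda_{\min}$. If $|\zeta\Lambda_n|\leq C_*$, then $y_n$ lies in a fixed finite set, and for $a\leq n$ we have, in $\C$,
\begin{equation}\label{expansion}
\tfrac12\zeta\Lambda_n=\Lambda_nY_a+O(|\Lambda_n/\Lambda_a|),\qquad
\Lambda_nY_a=y_n+\sum_{a\leq i<n}d_i\Lambda_n/\Lambda_i.
\end{equation}
The second formula shows that $h(\Lambda_nY_a)\leq C_h(n-a+1)$ for a constant $C_h$.

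\begin{definition}
For $g\in S^1$, let $k(g,r)$ be the least number of non-zero digits among $d_{n-r},\ldots,d_{n-1}$. The minimum is over all $\omega$, $n\geq r$ and $\zeta$ with $1\leq|\zeta\Lambda_n|\leq C_*$ and $\ang{\zeta\Lambda_n}=g$.
\end{definition}

For $\zeta=\xi e$ with $\xi\neq0$ real, $\ang{\zeta\Lambda_n}$ equals
\[
g_n:=e^2\ang{\Lambda_n}.
\]
This is the direction at time $n$. It lies in $g_0G_n$, where $G_n:=\{\prod_j\ang{\lambda_j}^{a_j}:|a_j|\leq sn\}$. For the rest of the paper, we put
\[
L:=\lceil2C_0\log\ell/\log(1/\lambda_{\max})\rceil,\qquad M:=\lceil\log^2\ell\rceil.
\]

\begin{lemma}\label{shallow}
For $g_0\in S^1$ and an integer $1\leq k\leq L$, the number of $g\in g_0G_{3\ell}$ with $k(g,L)\leq k$ is at most $C|\calD|^k(6sL/k)^{mk}$.
\end{lemma}

\begin{proof}
The number $\Lambda_nY_{n-L}$ determines $g$ up to $C\lambda_{\max}^L\leq C\ell^{-2C_0}$. By Theorem \ref{baker}, $G_{3\ell}$ is $\ell^{-C_0}$-separated, so $g$ is determined exactly. It remains to count the sums in \eqref{expansion} with $k$ digits, some of which may be zero. The exponents of $\lambda_j$ in the $k$ ratios $\Lambda_n/\Lambda_i$ form a monotone sequence in $[0,sL]$. For each $j$, there are at most $(6sL/k)^k$ such sequences.
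\end{proof}

For an integer $R\geq1$, call $g\in S^1$ \emph{$R$-resonant} if $|g-\ang u|\leq\lambda_{\max}^{MR/2}$ for some $u\in F\setminus\{0\}$ with $h(u)\leq4C_hR$. This notion depends on $\ell$ through $M$.

\begin{lemma}\label{gap}
\textup{(a)} Suppose that $0<|\zeta\Lambda_n|\leq C_*$, and that $\ang{\zeta\Lambda_n}$ is not $R$-resonant. If $Y_a=Y_b$ for some $a\leq n-MR$ and $n-3R\leq b\leq n$, then $|\zeta\Lambda_a|\leq C$. In particular, $|\zeta\Lambda_n|<1$.

\textup{(b)} If $g,g'\in g_0G_{3\ell}$ are $R$-resonant, then $h(g/g')\leq CR$.
\end{lemma}

\begin{proof}
(a) The number $u:=\Lambda_nY_b=\Lambda_nY_a$ has height at most $4C_hR$. If $u\neq0$, then $|u|\geq\exp(-CR)$, and \eqref{expansion} shows that $\ang{\zeta\Lambda_n}$ is $R$-resonant. So $u=0$, and the claim follows from \eqref{expansion}.

(b) With $u,u'$ as in the definition, $|(g/g')\ang{u'/u}-1|\leq2\lambda_{\max}^{MR/2}$. By Theorem \ref{baker}, the left hand side is zero or at least $\ell^{-CR}$. Hence $g/g'=\ang{u/u'}$.
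\end{proof}

\section{Proof of Theorem \ref{mainMeasure}}

We first choose the model. For the models of Proposition \ref{disint}, $\log(1/\lambda_{\max})$ is comparable to $s$, with constants depending only on $\Psi$. By \eqref{alphabet}, the bound in Lemma \ref{shallow} with $k=\lceil\theta L\rceil$ is therefore at most $\ell^{1/12}$, if $\theta>0$ is small enough in terms of $\Psi$ alone. Fix such a $\theta$, and apply Proposition \ref{disint} with $\epsilon=\theta/10$.

Let $r:=\lceil\ell^{c_2}\rceil$, where the small constant $c_2>0$ is specified below. Call $g\in S^1$ \emph{good} if every $g'\in gG_r$ satisfies $k(g',L)>\theta L$ and is not $R$-resonant for any $R\leq r$. The group $G$ has $\lesssim R^m$ elements of height at most $CR$. So Lemmas \ref{shallow} and \ref{gap}(b) give, for small $c_2$,
\begin{equation}\label{fewBad}
|\{g\in g_0G_{2\ell}:g\text{ is not good}\}|\lesssim r^m(\ell^{1/12}+r^{m+1})\leq\ell^{1/6}.
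\end{equation}

\subsection{Fourier decay on average}
We use the bound of Amoroso and Viada \cite[Theorem 6.2]{AV} for unit equations, which improves the one in \cite{ESS}. For $a_1,\ldots,a_n\in\C\setminus\{0\}$, the equation $a_1x_1+\cdots+a_nx_n=1$ has at most
\begin{equation}\label{units}
(8n)^{4n^4(n+mn+1)}
\end{equation}
solutions in $\Gamma^n$ without a vanishing subsum.

\begin{proposition}\label{decay}
Let $A\geq1$. If $\ell$ is large and $e^2$ is good, then for every $\xi\in\R$,
\[
\E\big[\mathbf 1_{\{1\leq|\xi\Lambda_r|\leq C_*\}}\widehat\Pi^{\beta_*}_{0,r}(\xi)^2\big]\leq\ell^{-A}.
\]
\end{proposition}

\begin{proof}
Fix $\zeta=\xi e$. Whether $n$ is loud is determined by $\Lambda_n$, and $\omega_n$ is independent of the past. So the event that at least $k$ times in $[0,r)$ are loud contributes at most $\exp(-ck)$. By \eqref{loud}, it remains to bound the probability of the event $\mathcal E$ that $1\leq|\zeta\Lambda_r|\leq C_*$ and at most $(\log\ell)^{1.1}$ of $d_0,\ldots,d_{r-1}$ are non-zero.

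Let $H:=\lceil(\log\ell)^{1/8}\rceil$ and $r':=\lceil r^{1/4}\rceil$. For $\Delta\neq0$, consider all representations of $\Delta$ as a sum of at most $H$ terms $d/x$, with $d\in\calD$ and $x\in\Gamma$, without a vanishing subsum. Let $S(\Delta)$ be the set of all $x$ which occur in them, and let $S(0):=\emptyset$. By \eqref{units},
\[
|S(\Delta)|\leq\exp(CH^6)=r^{o(1)}.
\]
For $a+2r'\leq b\leq r$, let $\mathcal H(a,b)$ be the event that $\Lambda_i\in S(Y_a-Y_b)$ for some $i\in[a+r',b-r']$. We claim that
\begin{equation}\label{hit}
\tn(\mathcal H(a,b)\mid\omega_0,\ldots,\omega_{a-1})\leq r^{-1/10}.
\end{equation}

In the vector space $\Gamma\otimes\R$, the steps $\lambda(\tau)$ span at least a plane. Their mean is non-zero, because $|\lambda(\tau)|<1$. So there are types $\tau,\tau'$ such that $\kappa:=\lambda(\tau)/\lambda(\tau')$ is linearly independent of the mean. Choose a homomorphism $\phi\colon\Gamma\to\R$ with $\phi(\kappa)=0$ and $\E\phi(\lambda(\omega_0))>0$. Call $j\in[0,r')$ \emph{free} if $\{\omega_{a+j},\omega_{b-1-j}\}=\{\tau,\tau'\}$. By Hoeffding's inequality, the following holds outside an event of probability $1/r$. There are at least $cr'$ free indices, and $\phi(\Lambda_i)$ takes each value at most $\log^2r$ times for $i\in[a+r',b-r']$.

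Now condition on everything except the orders within the free pairs. This fixes $\Lambda_a$ and $\Lambda_b$, hence also $S(Y_a-Y_b)$. For $i\in[a+r',b-r']$ we have $\Lambda_i=\Lambda_i'\kappa^X$, where $\Lambda_i'$ is fixed and $X$ is a symmetric binomial variable which does not depend on $i$. At most $|S(Y_a-Y_b)|\log^2r$ values of $X$ lead to $\mathcal H(a,b)$. Each has probability $\lesssim r^{-1/8}$, and \eqref{hit} follows.

Let $R_l:=\lceil r^{1/2}\rceil(4M)^l$. The intervals $I_l:=[r-2MR_l,r-R_l]$ are disjoint. They lie in $[0,r]$ for $0\leq l<l_0$, where $l_0\sim\log r/\log\log\ell$. Fix $H+1$ candidates for $a$ in $[r-2MR_l,r-MR_l]$, and $H+1$ candidates for $b$ in $[r-2R_l,r-R_l]$, at mutual distances at least $3r'$. Let $\mathcal H_l$ be the union of the corresponding events $\mathcal H(a,b)$. It has probability at most $r^{-1/20}$ given the types before $I_l$, and it does not depend on the types after $I_l$.

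Suppose that $\mathcal E$ occurs. Then at least $l_0/2$ of the intervals $I_l$ contain at most $H$ non-zero digits. For such an $l$, choose candidates $a,b$ at distance more than $r'$ from these digits. Since $e^2$ is good, Lemma \ref{gap}(a) gives
\[
\sum_{a\leq i<b}d_i/\Lambda_i=Y_a-Y_b\neq0.
\]
After deleting vanishing subsums, we see that $\mathcal H(a,b)$ occurs. Thus $\tn(\mathcal E)\leq2^{l_0}r^{-l_0/40}$, which decays faster than every power of $\ell$.
\end{proof}

\subsection{A polynomial $L^2$ bound}

\begin{proposition}\label{poly}
If $c_2$ is small enough and $e^2$ is good, then $w_{\beta_*}(0,r)\leq C\log\ell$ with probability at least $1-\ell^{-3}$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$ be small. Call $n\in[L,r)$ \emph{typical} if $w_0(n-L,n)\leq\epsilon L$ and at most $\theta L/4$ of the types in $[n-L,n)$ are inactive. Let $n$ be typical and $\xi\in A_n$. Since $k(g_n,L)>\theta L$, at least $\theta L/5$ times in $[n-L,n)$ are both loud and active. Hence, for a suitable $\epsilon$ and some $c_1>0$,
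\[
E_{\beta_*}(n,L)\leq C\exp(\epsilon L-c\beta_*\theta L)\leq\ell^{-c_1}.
\]

Cut $[n-L,n)$ into windows of a large fixed length, and apply subadditivity, Lemma \ref{subexp} and the Azuma--Hoeffding inequality. After decreasing $c_1$, we find that $n$ is atypical with probability at most $\ell^{-c_1}$, given the types before $n-L$. The constant $c_1$ does not depend on $c_2$, and we require $c_2<c_1/2$.

The probability of finding $J$ atypical times at mutual distances at least $L$ is at most $(r\ell^{-c_1})^J$. This is at most $\ell^{-3}$ for a large constant $J$. Otherwise there are at most $2JL$ atypical times, and \eqref{increment} gives $w_{\beta_*}(0,r)\leq CL+CJL+r\ell^{-c_1}$.
\end{proof}

\subsection{Concluding the proof}
Fix a Schwartz function $\varphi$ with $\mathbf 1_{[-1,1]}\leq\hat\varphi\leq\mathbf 1_{[-2,2]}$. Let $\varphi_n^\omega(x):=|\Lambda_n|^{-1}\varphi(x/|\Lambda_n|)$, and put
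\[
f_n^e:=\E\big[\pi_{e\sharp}\eta^\omega*(\varphi^\omega_{n+1}-\varphi^\omega_n)\big].
\]
Then $\|f_n^e\|_1\leq C$, and $\pi_{e\sharp}\mu=\pi_{e\sharp}\mu*\varphi+\sum_nf_n^e$ as distributions. Every term depends continuously on $e$ in $L^1$. So it suffices to prove that, uniformly in $e$,
\begin{equation}\label{goal}
\sum_{\ell\leq n<2\ell}\|f_n^e\|_1\lesssim\ell^{-1/6}.
\end{equation}

We first show that $\|f_r^e\|_1\leq\ell^{-2}$ if $e^2$ is good. The exceptional event in Proposition \ref{poly} contributes $\lesssim\ell^{-3}$. Let $f$ be the contribution of its complement $\Omega_0$. The Fourier transform of $\varphi^\omega_{r+1}-\varphi^\omega_r$ is supported where $1\leq|\xi\Lambda_r|\leq C_*$. By \eqref{dom}, the Cauchy--Schwarz inequality in $\omega$, and Proposition \ref{decay},
\[
\|f\|_2^2\leq\ell^{-A}\,\E\Big[\mathbf 1_{\Omega_0}\int_{|\xi\Lambda_r|\leq C_*}|\hat\nu^{\beta_*}_{0,r}(\xi)|^2\,d\xi\Big]\leq\ell^{C-A}.
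\]
Outside a fixed interval, $f$ has $L^1$ norm $\lesssim\lambda_{\max}^r$. Taking $A$ large proves the claim.

Now let $e$ be arbitrary. Condition on the first $n-r$ types. Their contribution is a convolution with a probability measure, which does not increase the $L^1$ norm. After rescaling, we obtain $\|f_n^e\|_1\leq\E\|f_r^{e'}\|_1$ with $e'=e\Lambda_{n-r}/|\Lambda_{n-r}|$. Therefore
\[
\|f_n^e\|_1\leq\ell^{-2}+C\,\tn(g_{n-r}\text{ is not good}).
\]
By \eqref{fewBad}, the estimate \eqref{goal} follows once we know that
\begin{equation}\label{green}
\sum_{\ell/2\leq n\leq2\ell}\tn(S_{sn}=\mathbf x)\lesssim\ell^{-1/3},\qquad\mathbf x\in\Z^\rho,
\end{equation}
where $S_n$ is the random walk with steps $\mathbf x_j$ and weights $p_j$.

Let $\rho'\in\{\rho-1,\rho\}$ be the dimension of the affine span of the steps. The standard concentration bound for lattice walks gives $\tn(S_n=\mathbf x)\lesssim n^{-\rho'/2}$. This proves \eqref{green} if $\rho'\geq3$. If $\rho'=\rho-1$, then $\rho'\geq1$, and the position determines the time, so at most one term is non-zero. In the remaining case $\rho'=\rho=2$, and the walk has non-zero mean. By Hoeffding's inequality, all but $O(\ell^{0.6})$ terms are then at most $\ell^{-2}$, and the others are $O(1/\ell)$. This completes the proof of Theorem \ref{mainMeasure}.

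\section{Proofs of Theorems \ref{mainSet} and \ref{mainHom}}\label{s:rankOne}

\subsection{The setting for rank one}\label{ss:setting}
In this section there are two types $\tau_0,\tau_1$, which may coincide. We assume that
\begin{itemize}
\item both types are active, and $\lambda(\tau_1)/\lambda(\tau_0)$ is real and positive,
\item $\gamma:=\ang{\lambda(\tau_0)}$ is not a root of unity,
\item the model consisting of $\tau_0$ alone is supercritical.
\end{itemize}
Let $\Omega_*$ be the set of sequences with $\omega_n=\tau_0$ whenever $n$ is not a perfect square. Note that $g_n=e^2\gamma^n$ does not depend on $\omega$. We abbreviate $k(n,r):=k(g_n,r)$, and write
\[
w^*_\beta(\ell):=\sup\{w_\beta(a,b):b-a\leq\ell,\ e\in S^1,\ \omega\in\Omega_*\},\qquad
\ell_\alpha:=\lceil\exp((\log\ell)^\alpha)\rceil.
\]
A window of length $\ell$ contains at most $\sqrt\ell+1$ squares. Cutting at these and applying Lemma \ref{subexp} to $\tau_0$, we get $w_0^*(\ell)=o(\ell)$. The main task is to improve this considerably.

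\begin{proposition}\label{rankOneProp}
For every $\beta>0$, we have $w_\beta^*(\ell)\leq C_\beta\sqrt{\log\ell}$.
\end{proposition}

We have four tools. First, since all types are active, \eqref{loud} gives
\begin{equation}\label{test}
E_{\beta+\delta}(n,r)\leq C\,W_\beta(n-r,n)\exp(-c\delta k(n,r)),\qquad r\leq n,\ 0<\delta\leq1.
\end{equation}
Second, very few times admit frequencies with few non-zero digits. We postpone the proof of this to Appendix \ref{appendix}.

\begin{proposition}\label{count}
For $\alpha,\delta\in(0,1)$, the following holds for all $\chi<1$ close enough to $1$. If $\ell$ is large and $k\geq(\log\ell)^\chi$, then a window of length $\ell$ contains at most $\exp(\delta k)$ times $n$ with $k(n,\ell_\alpha)\leq k$.
\end{proposition}

Summing over $k$, we see that after removing at most $\ell_\chi$ times from the window,
\begin{equation}\label{summed}
\sum_n\exp(-2\delta k(n,\ell_\alpha))\leq C_\delta\exp(-\delta(\log\ell)^\chi).
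\end{equation}
Third, resonant times are confined to a single interval.

\begin{lemma}\label{oneInterval}
Let $I$ be a window of length at most $\ell$.
\begin{itemize}
\item[(a)] Given $R,J\geq1$, there is an interval of length at most $RM^J$ such that, for $n\in I$ outside it, $g_n$ is $RM^l$-resonant for at most $J/2$ values $0\leq l<J$.
\item[(b)] Given $r\geq M^4$, we have $k(n,r)\geq c\log r/\log\log\ell$ for all $n\in I$ outside an interval of length at most $r$.
\end{itemize}
\end{lemma}

\begin{proof}
Two times $n,n'$ which violate the conclusion of (a) are resonant at a common scale. By Lemma \ref{gap}(b), $|n-n'|h(\gamma)\leq CRM^{J-1}$. Since $h(\gamma)>0$, this proves (a). For (b), take $R=1$ and the largest $J$ with $M^J\leq r$. By Lemma \ref{gap}(a), each non-resonant scale $M^l$ forces a non-zero digit in $[n-M^{l+1},n-M^l)$.
\end{proof}

\subsection{A smoothing inequality}
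The estimate \eqref{test} is useless when $\log W_\beta$ is much larger than $k(n,r)$. Our fourth tool reduces $\log W_\beta$ by a constant \emph{factor}, however large it is. It resembles Pl\"unnecke's theorem that adding a basis increases density, and we derive it from a logarithmic Sobolev inequality.

Fix a Schwartz probability density $\Phi$ with $\Phi(0)>0$ and $\hat\Phi$ supported in $[-1,1]$. By Poisson summation, $u(j):=\epsilon_0\Phi(\epsilon_0j)$ is a probability measure on $\Z$, and $\hat u(\xi)=0$ when $\dist(\xi,\Z)\geq\epsilon_0$.

\begin{lemma}\label{plunnecke}
Let $x_1,\ldots,x_N\in\R$. Let $U$ be the law of $\sum_ij_ix_i$, where the $j_i$ are independent with law $u$. Define $\Pi_\delta$ by $\hat\Pi_\delta(\xi)=\exp(-4\delta\sum_i\sin^2(\pi\xi x_i))$. If $f\geq0$ is bounded and integrable, then
\[
\|\Pi_\delta*f\|_2\leq\|f\|_2^{\vartheta}\,\|U*f\|_2^{1-\vartheta},\qquad\vartheta=\exp(-c\delta),
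\]
where $c>0$ depends only on $u$.
\end{lemma}

\begin{proof}
Write $\operatorname{Ent}(X)=\E[X\log(X/\E X)]$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that $\operatorname{Ent}((X+a)^2)\leq\operatorname{Ent}(X^2)+2\E X^2$ for $a\in\R$. For a function $X$ on $(\Z,u)$, we also have $\E X^2\geq u(j)X(j)^2$ for every $j$. Applying both facts to $X-X(0)$ gives
\[
\operatorname{Ent}(X^2)\leq\sum_ju(j)\big(2+\log\tfrac1{u(j)}\big)(X(j)-X(0))^2.
\]
Now let $X_x:=f(x-\sum_ij_ix_i)$. The entropy of $X_x^2$ is at most the sum of its expected entropies in the individual variables $j_i$, see \cite[Proposition 5.6]{Le}. We integrate in $x$, and use $\|f-f(\cdot-jx_i)\|_2\leq|j|\,\|f-f(\cdot-x_i)\|_2$ and the rapid decay of $u$. This yields
\[
\int\operatorname{Ent}(X_x^2)\,dx\leq C\sum_i\|f-f(\cdot-x_i)\|_2^2=:C\,\mathcal Q(f).
\]
By Jensen's inequality, $\operatorname{Ent}(X^2)\geq\E X^2\log(\E X^2/(\E X)^2)$ for $X\geq0$. The log-sum inequality in $x$ therefore gives
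\[
\|f\|_2^2\log(\|f\|_2/\|U*f\|_2)\leq C\,\mathcal Q(f).
\]
Let $f_\delta:=\Pi_\delta*f$. By Plancherel's theorem, $\partial_\delta\|f_\delta\|_2^2=-2\mathcal Q(f_\delta)$. Since $\|U*f_\delta\|_2\leq\|U*f\|_2$, the function $z(\delta):=\log(\|f_\delta\|_2/\|U*f\|_2)$ satisfies $z'\leq-cz$. Integrating proves the lemma.
\end{proof}

\begin{cor}\label{heal}
Suppose that $g_n$ is not $R$-resonant, $0\leq a\leq n-MR$, and $n-2R\leq b\leq n$. Then
\[
\log^+W_{\beta+\delta}(a,n)\leq\exp(-c\delta)\log^+W_{\beta+\delta}(b,n)+w_\beta(a,b)+C.
\]
\end{cor}

\begin{proof}
Let $\Phi_n(x):=|\Lambda_n|^{-1}\Phi(x/|\Lambda_n|)$, so that $\|\sigma*\Phi_n\|_2\sim\|\sigma\|_n$ for positive $\sigma$. Apply Lemma \ref{plunnecke} to
\[
f:=\sigma*\nu^\beta_{a,b}*\nu^{\beta+\delta}_{b,n}*\Phi_n
\]
and the numbers $\re(e\Lambda_iv)$ with $a\leq i<b$ and $v\in B$. Then $\Pi_\delta*f=\sigma*\nu^{\beta+\delta}_{a,n}*\Phi_n$, and $\|f\|_2\lesssim W_\beta(a,b)W_{\beta+\delta}(b,n)\|\sigma\|_a$. If $\hat U(\xi)\hat\Phi_n(\xi)\neq0$, then no time in $[a,b)$ is loud, so $Y_a=Y_{b-1}$. Lemma \ref{gap}(a) gives $|\xi\Lambda_a|\leq C$. Hence $\|U*f\|_2\lesssim\|\sigma\|_a$, and the claim follows.
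\end{proof}

\subsection{Proof of Proposition \ref{rankOneProp}}
We improve the bound for $w^*_\beta$ in stages, increasing $\beta$ a little each time. We may assume that $\beta\leq1/4$. Constants may now depend on $\beta$ and on the exponents being fixed.

Suppose that $w^*_{\beta'}(\ell)\leq\ell^\alpha$ for large $\ell$. Let $\beta''>\beta'$ and $\alpha<\alpha'<\alpha''<1$. Use Lemma \ref{shallow} with $k=\lceil(\log\ell)^{(\alpha'+\alpha'')/2}\rceil$, and then \eqref{test} with $r=L$. This shows that
\begin{equation}\label{star}
E_{\beta''}(n,L)\leq1/\ell_{\alpha'}\quad\text{for all but }\ell_{\alpha''}\text{ times in any window of length }\ell.
\end{equation}

\begin{lemma}\label{stage1}
There is $\chi\in(1/2,1)$ such that for every window $I$ of length at most $\ell$, and every $t>0$,
\[
\sum_{n\in I}\min\{t,E_\beta(n,\ell_\chi)\}\leq1+t\ell_\chi.
\]
In particular, $w_\beta^*(\ell)\lesssim\ell_\chi$.
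\end{lemma}

\begin{proof}
By Lemma \ref{shallow}, there is $\theta>0$ such that $k(n,L)>\theta L$ for all but $\ell^{1/2}$ times in $I$. For the other times $n\geq L$, \eqref{test} and $w_0^*(L)=o(L)$ give $E_{\beta/3}(n,L)\leq\ell^{-c}$. By \eqref{increment}, $w^*_{\beta/3}(\ell)\leq\ell^\alpha$ for some $\alpha<1$.

Now apply \eqref{star} with $\beta''=2\beta/3$. Let $\calB$ consist of the exceptional times in $I$ and the left endpoint of $I$, and let $r:=\ell_{\alpha'}$. If $n\in I$ and $\dist(n,\calB)>r$, then $w_{2\beta/3}(n-r,n)\leq L^\alpha+1$ by \eqref{increment}. Hence
\[E_\beta(n,r)\leq C\exp(L^\alpha-c\,k(n,r)).
\]
Apply \eqref{summed} with an exponent $\chi'>\alpha''$. After removing $\ell_{\chi'}$ times, these bounds sum to at most $1$. In total we have excluded at most $3r|\calB|+\ell_{\chi'}$ times. This is at most $\ell_\chi$ if $\chi>\chi'$. The last claim follows from \eqref{increment}, taking for $t$ a large constant.
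\end{proof}

Fix this $\chi$, and put $\alpha:=(1-\chi)/10$ and $P:=(\log\ell)^\alpha$. Let $I$ be a window of length $\ell$. We call $(\beta',r,\calB)$ \emph{admissible} if $\beta'\geq\beta$, $r\geq\ell_\chi$, the set $\calB\subset I$ contains the left endpoint of $I$, and
\[
E_{\beta'}(n,r)\leq1/\ell_\chi\qquad\text{for all }n\in I\text{ with }\dist(n,\calB)>r.
\]
By Lemma \ref{stage1}, these terms sum to at most $2$. Cut $I$ at the points of $\calB$. In each piece, estimate the two ends by $w^*_{\beta'}$ and the middle by \eqref{increment}. This gives
\begin{equation}\label{cut}
w_{\beta'}(I)\leq2|\calB|\,(w^*_{\beta'}(2r)+1).
\end{equation}

\begin{lemma}\label{stage2}
Let $r_0:=2\lceil\ell^{1/1000}\rceil$. There is an admissible triple $(3\beta,r_0,\calB_0)$ with $|\calB_0|\leq\ell_\alpha$. Moreover, $w_{3\beta}(a,b)\leq P$ for every window $[a,b)\subset I$ at distance more than $r_0$ from $\calB_0$.
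\end{lemma}

\begin{proof}
Choose $\alpha/2=\alpha_1<\cdots<\alpha_N=1$ with $\chi\alpha_{i+1}<\alpha_i$. Define
\[
s_0:=L,\qquad s_i:=\ell_{\alpha_i}\ \ (1\leq i<N),\qquad s_N:=r_0/2,\qquad s_{N+1}:=\ell,
\]
and $\beta_i:=(2+i/N)\beta$. By Lemma \ref{stage1}, $w_\beta^*(\ell)\leq\ell^{\alpha/5}$. So \eqref{star} gives $E_{2\beta}(n,L)\leq1/s_1$ for all but $\ell_{2\alpha/3}$ times in $I$. Let $\calB_0$ consist of these exceptional times, the left endpoint of $I$, and a point of the exceptional interval in Lemma \ref{oneInterval}(b) for each of $r=s_1,\ldots,s_N$.

We show by induction on $i\leq N$ that
\begin{equation}\label{induct}
\sum_{n\in I'}E_{\beta_i}(n,s_i)\leq2
\end{equation}
for all windows $I'\subset I$ with $|I'|\leq s_{i+1}$ and $\dist(I',\calB_0)>2s_i$. This is clear for $i=0$. Suppose that it holds for the indices less than $i$. By \eqref{increment}, every window $[a,b)\subset I$ of length at most $s_i$, at distance more than $2s_{i-1}$ from $\calB_0$, satisfies
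\begin{equation}\label{clean}
w_{\beta_{i-1}}(a,b)\leq w_\beta^*(L)+2i\leq(\log\ell)^{\alpha/4}.
\end{equation}
If $n\in I$ and $\dist(n,\calB_0)>2s_i$, then \eqref{clean} applies to $[n-s_i,n)$. By \eqref{test} and Lemma \ref{oneInterval}(b),
\[
E_{\beta_i}(n,s_i)\leq C\exp\Big((\log\ell)^{\alpha/4}-\frac{c(\log\ell)^{\alpha_i}}{\log\log\ell}\Big)\leq\frac1{(s_{i+1})_\chi}.
\]
Since $(s_{i+1})_\chi\leq s_i$, Lemma \ref{stage1} at length $s_{i+1}$ gives \eqref{induct}. The last display with $i=N$ proves admissibility, and \eqref{clean} with $i=N+1$ proves the second claim.
\end{proof}

By \eqref{cut}, we have $w^*_{3\beta}(\ell)+1\leq3\ell_\alpha(w^*_{3\beta}(\ell^{1/2})+1)$. Iteration gives
\begin{equation}\label{apriori}
w^*_{3\beta}(\ell)\leq\exp(CP).
\end{equation}
This bound is good enough for Corollary \ref{heal} to eliminate any isolated point of $\calB$.

\begin{lemma}\label{stage3}
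There is an admissible triple $(4\beta,r,\calB)$ with $r\leq\ell^{2/1000}$ and $|\calB|\leq6$.
\end{lemma}

\begin{proof}
Let $\delta:=P^{-2}$ and $J:=\lceil P^4\rceil$. Suppose that $(\beta',r,\calB)$ is admissible, with $\beta'\geq3\beta$ and $r\geq r_0$. Put $R_l:=10\ell_\alpha rM^l$ for $0\leq l\leq J$. We will construct an admissible triple
\begin{equation}\label{newTriple}
(\beta'+2\delta,\,9R_J,\,\calB')\qquad\text{with}\qquad|\calB'|\leq|\calB|/2+3.
\end{equation}
This suffices. Indeed, start from Lemma \ref{stage2} and repeat the construction $\lceil2P\rceil$ times. At most six points remain. The first parameter increases by $O(1/P)$ in total, and $\log r$ increases by $O(P^5\log\log\ell)=o(\log\ell)$.

Call $b\in\calB$ \emph{isolated} if no other point of $\calB$ lies within distance $3R_J$. Choose a maximal set of non-isolated points with mutual distances greater than $6R_J$. It has at most $|\calB|/2$ elements. To obtain $\calB'$, add the left endpoint of $I$, a point of the exceptional interval in Lemma \ref{oneInterval}(a) for $(R_0,J)$, and a point of the exceptional interval in Lemma \ref{oneInterval}(b) for $r_0$.

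Let $n\in I$ with $\dist(n,\calB')>9R_J$. If $\dist(n,\calB)>r$, there is nothing to prove. Otherwise, $n$ is within distance $r$ of an isolated point which is not the left endpoint of $I$. Also, $n$ lies outside both exceptional intervals. It follows that $[n-2R_J,n-R_0]$ is contained in $I$, and has distance more than $r$ from $\calB$.

Since $|\calB_0|\leq\ell_\alpha$, we can choose $a_l\in[n-2R_l,n-R_l]$ with $\dist(a_l,\calB_0)>2r$. Lemma \ref{stage2} and \eqref{increment} give
\[
w_{\beta'}(a_{l+1},a_l)\leq w_{\beta'}(a_{l+1},a_{l+1}+r)+2\leq P+2.
\]
Let $z_l:=\log^+W_{\beta'+\delta}(a_l,n)$. We always have $z_{l+1}\leq z_l+P+2$. For at least $J/2$ values of $l$, Corollary \ref{heal} gives $z_{l+1}\leq\exp(-c\delta)z_l+P+C$. Using \eqref{apriori} for $z_0$, we obtain
\[
z_J\leq\exp(CP-c\delta J/2)+J(P+C)\leq3P^5.
\]
Finally, $k(n,n-a_J)\geq k(n,r_0)\geq c\log\ell/\log\log\ell$. So \eqref{test} gives
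\[
E_{\beta'+2\delta}(n,9R_J)\leq C\exp\big(3(\log\ell)^{5\alpha}-(\log\ell)^{1-3\alpha}\big)\leq1/\ell_\chi.
\]
This proves \eqref{newTriple}.
\end{proof}

By \eqref{cut}, we now have $w^*_{4\beta}(\ell)+1\leq13(w^*_{4\beta}(\ell^{3/1000})+1)$. Since $13<(1000/3)^{1/2}$, iteration gives $w^*_{4\beta}(\ell)\lesssim\sqrt{\log\ell}$. As $\beta$ was arbitrary, Proposition \ref{rankOneProp} is proved.

\subsection{From Proposition \ref{rankOneProp} to $L^2$ densities}
Let $\mu_*$ be the average of $\eta^\omega$ over $\Omega_*$, where the types at the squares are chosen by independent fair coin tosses.

\begin{proposition}\label{L2}
In the setting of Section \ref{ss:setting}, the measure $\pi_{e\sharp}\mu_*$ has a density in $L^2$ in each of the following cases:
\begin{itemize}
\item[(i)] $\lambda(\tau_0)\neq\lambda(\tau_1)$.
\item[(ii)] $\tau_0=\tau_1$, and $|\lambda(\tau_0)|_{\mathfrak p}<1$ at some place $\mathfrak p$ of $F$ other than the given one.
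\item[(iii)] $e$ is algebraic.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\hat\mu_*(\xi e)=\sum_nX_n(\xi)$ for $|\xi|>1$, where $X_n(\xi):=\E[\mathbf 1_{A_n}(\xi)\hat\eta^\omega(\xi e)]$. We show that $\sum_n\|X_n\|_2<\infty$. By \eqref{dom} and Proposition \ref{rankOneProp}, there is $\delta>0$ such that
\begin{equation}\label{annulus}
\|\hat\eta^\omega(\cdot\,e)\|_{L^2(A_n)}\leq C\exp\big(C\sqrt{\log\ell}-2\delta k(n,n)\big),\qquad\ell\leq n<2\ell,\ \omega\in\Omega_*.
\end{equation}
Apply \eqref{summed} with $\alpha=1/2$ and some $\chi>1/2$. Apart from at most $\ell_\chi$ exceptional times, the bounds \eqref{annulus} sum to at most $\exp(-c(\log\ell)^\chi)$. This is summable over dyadic $\ell$, so only the exceptional times remain.

In case (i), the condition $\xi\in A_n$ determines, up to $O(1)$, the outcome of a binomial variable with about $\sqrt n$ trials. Hence $\tn(\xi\in A_n)\lesssim n^{-1/4}$. By the Cauchy--Schwarz inequality and \eqref{annulus}, $\|X_n\|_2\leq\ell^{-1/8+o(1)}$. This suffices, since $\ell_\chi=\ell^{o(1)}$.

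In the other cases, it suffices to show that $k(n,n)\geq c\log\ell/\log\log\ell$ for \emph{all} $n\in[\ell,2\ell)$. In case (iii), suppose that $g_n$ is $R$-resonant. Theorem \ref{baker} gives $e^2\gamma^n=\ang u$ with $h(u)\lesssim R$, and hence $n\lesssim R$. So there are no resonant scales $R\leq\sqrt\ell$, and we conclude as in Lemma \ref{oneInterval}(b).

In case (ii), let $1\leq|\zeta\Lambda_n|\leq C_*$, and suppose that $Y_a=Y_{n-R}$ with $a=n-C'R\geq0$. The number $u:=\Lambda_nY_{n-R}=y_a\lambda(\tau_0)^{n-a}$ has height $\lesssim R$. Also $|y_a|_{\mathfrak p}\lesssim1$. For finite $\mathfrak p$ this holds because $y_a\in\mathfrak L$, and for infinite $\mathfrak p$ it follows from \eqref{round}. If the constant $C'$ is large, Liouville's inequality forces $u=0$, which contradicts \eqref{expansion}. Thus every window $[n-C'R,n-R)$ contains a non-zero digit, and $k(n,n)\geq c\log n$.
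\end{proof}

\subsection{Concluding the proofs}
We first record an observation. Suppose that $\Gamma$ has rank one, but $\Psi$ is not of Pisot--Salem type. Then $|\lambda_j|_{\mathfrak p}<1$ for some $j$ and some place $\mathfrak p$ other than the given one. Any two of the $\lambda_j$ have a common positive power. Therefore
\begin{equation}\label{place}
|\lambda_\bw|_{\mathfrak p}<1\qquad\text{for all non-empty words }\bw.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainSet}]
We extract a homogeneous subsystem, as in \cite{PS}. Let $1+2\epsilon<\Hd K$, and let $C'$ be a large constant. For small $\delta$, the set $K$ contains $\delta^{-1-2\epsilon}$ points which are $C'\delta$-separated. Each lies in a set $\psi_\bw(K)$ with $|\lambda_\bw|\sim\delta$, and $\lambda_\bw$ takes $\lesssim\log^m(1/\delta)$ values. So there is a family $\calW$ of words with a common, arbitrarily small linear part $\lambda_*$, such that $|\calW|\geq|\lambda_*|^{-1-\epsilon}$ and the points $\psi_\bw(0)$ are $(2R_0+3)|\lambda_*|$-separated. Here $R_0$ is the radius from Section \ref{s:model}.

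Suppose that $\rho\geq2$. Consider the maps $\psi_{\bw\bv}$, where $\bw\in\calW$, and $\bv$ is empty or a single letter. This system has rotation rank $\rho$. Let $\bw$ be uniform, and give $\bv$ independent positive weights such that the mean rotation is non-zero. Conditioning on the words $\bv$ expresses the resulting self-similar measure through a model with separated types. This model satisfies \eqref{super} if $\lambda_*$ is small. So the measure has dimension greater than one, and Theorem \ref{mainMeasure} applies. The measure is supported on $K$, which proves the theorem in this case.

Suppose that $\rho=1$. If $\Gamma$ has rank at least two, then it contains a positive real number $\lambda_{\bv_1}/\lambda_{\bv_0}\neq1$. Otherwise take $\bv_0=\bv_1$. Fix a rich word $\bu_0$. For $i=0,1$, let $\tau_i$ be the type formed by the maps $\psi_{\bu\bw\bv_i}$, where $\bu$ is a uniformly random rearrangement of $\bu_0$, and $\bw\in\calW$ is uniform. More precisely, $\eb(\tau_i)$ is the law of $\lambda_{\bu_0}\psi_\bw(0)$, and $\es(\tau_i)$ is the law of $\psi_\bu(0)+\lambda_{\bu_0}\lambda_*\psi_{\bv_i}(0)$.

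If $\ang{\lambda(\tau_0)}$ is a root of unity, append a letter with irrational rotation to both $\bv_i$. The types are active and separated, and \eqref{super} holds if $\lambda_*$ is small. We are thus in the setting of Section \ref{ss:setting}, and $\mu_*$ is supported on $K$. Part (a) follows from cases (i) and (ii) of Proposition \ref{L2}, using \eqref{place}. Part (b) follows from case (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainHom}]
Write $\mu=\Asterisk_{n\geq0}\lambda^n_\sharp\eta$ with $\eta=\sum_jp_j\delta_{t_j}$. We use one type, with linear part $\lambda^s$. Its small part consists of the first $s_0$ factors, where $s_0$ is the length of a rich word, and its big part consists of the next $s-s_0$ factors. Then $\mu_*=\mu$, and the type is active.

Let $p:=\min p_j$. The measure $\es^\omega$ gives mass at least $p^{s_0n}$ to some disc of radius $C|\lambda|^{sn}$. Since $\mu$ has finite $t$-energy,
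\[
(\eb^\omega\times\eb^\omega)\{|x-y|\leq|\lambda|^{sn}\}\lesssim p^{-2s_0n}|\lambda|^{tsn}.
\]
So the model is supercritical for large $s$, and Proposition \ref{L2} applies as before.
\end{proof}

\appendix

\section{Counting directions with few digits}\label{appendix}

We prove Proposition \ref{count}. Recall that $\gamma\in S^1$ is algebraic and not a root of unity. By Theorem \ref{baker}, $|\gamma^n-1|\geq\ell^{-C}$ for $0<|n|\leq\ell$. Throughout, $\calN$ is a set of integers of diameter at most $\ell$, and $R\geq\log\ell$.

Baker's theorem controls approximations of height $R$ and precision $\exp(-CR\log\ell)$. The next lemma allows a much weaker precision, at the cost of some exceptions.

\begin{lemma}\label{detLemma}
There is $C_1$ with the following property. Let $2\leq T\leq\ell$ and $t\in\C$. Suppose that non-zero numbers $v_n$, $n\in\calN$, lie in a common field of degree at most $T$, and satisfy
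\[
h(v_n)\leq R,\qquad|t\gamma^n/v_n-1|\leq\exp(-T^{C_1}R).
\]
Then $|\calN|\leq\ell^{1/T}(TR)^{C_1}$.
\end{lemma}

\begin{proof}
Write $\gamma=\exp(2\pi i\vartheta)$. Put $\ba(n):=(n,\lfloor n\vartheta\rfloor)$ and $z(a_1,a_2):=2\pi i(a_1\vartheta-a_2)$, so that $\gamma^n=\exp z(\ba(n))$. Let
\[
D_1:=C'T^2,\qquad D_0:=\lceil D_1^2R/\log\ell\rceil,\qquad D:=D_0D_1,
\]
where $C'$ is a large integer. The constant $C_1$ will be much larger than $C'$. If the lemma fails, then by pigeonholing there is $\calN'\subset\calN$ with $|\calN'|>D^3$, on which $z(\ba(n))$ varies by at most $\ell^{-1/T}/(D_1+1)$.

Let $n_0\in\calN''\subset\calN'$ with $|\calN''|\geq2$. Put $\calA:=\{\ba(n)-\ba(n_0):n\in\calN''\}$, and let $V$ be the line or plane spanned by $\calA$. We claim that
\begin{equation}\label{claim}
\text{some non-zero polynomial on $V$ of degree at most $D$ vanishes on }\calA+\calA.
\end{equation}
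This leads to a contradiction. First, it shows that no line contains more than $D$ of the points $\ba(n)$, $n\in\calN'$. So for $\calN''=\calN'$, the space $V$ is the plane. Since $0\in\calA$, some irreducible component $\mathcal C$ of the curve in \eqref{claim} contains more than $D^2$ points of $\calA$. By B\'ezout's theorem, $\mathcal C+\ba$ is a component for every $\ba\in\calA$. Two of these translates coincide, so $\mathcal C$ is a line, which is impossible.

To prove \eqref{claim}, call $(\ba(n)-\ba(n_0),v_n/v_{n_0})$, $n\in\calN''$, the \emph{base points} in the group $\Z^2\times\C^*$. Let $\mathcal P$ be the set of products of at most $D_1+1$ base points. Every $(\ba,v)\in\mathcal P$ satisfies
\[
|\ba|\leq\ell^4,\quad h(v)\leq4D_1R,\quad|z(\ba)|\leq\ell^{-1/T},\quad|v-\exp z(\ba)|\lesssim D_1\exp(-T^{C_1}R).
\]
Consider the $N$ monomials $a_1^ia_2^jv^l$ with $i+j\leq D_0$ and $0\leq l<D_1$. If $V$ is a line, we only take $j=0$. We show that they are linearly dependent on $\mathcal P$. If not, their values at some $N$ points of $\mathcal P$ form a determinant $\Delta\neq0$, with $h(\Delta)\lesssim ND_0\log\ell$. By Liouville's inequality,
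\begin{equation}\label{lower}
\log|\Delta|\geq-CTND_0\log\ell.
\end{equation}

For an upper bound, replace $a_1^ia_2^j$ by $a_1^iz^j$, where $z=z(\ba)$. If $V$ is a line, replace $a_1^i$ by $z^i$ instead. This multiplies $|\Delta|$ by a factor $\ell^{O(ND_0)}$. Group the rows into blocks according to the remaining power of $a_1$. The average size of a block is at least $(D_0+2)D_1/2$. Within each block, make a unitary change of basis so that the $k$-th combination of the functions $z^j\exp(lz)$ vanishes to order at least $k-1$ at the origin. Each combination is bounded by $\sqrt N\exp(D_1)$ on the unit disc. By the Schwarz lemma, the entries in the $k$-th row of a block are at most $\ell^{CD_0-(k-1)/T}$. Here the error from replacing $v$ by $\exp z$ is absorbed, provided that $T^{C_1}\geq4D_1^3$. Multiplying over the rows, we get
\[
\log|\Delta|\leq(C-D_1/(4T))\,ND_0\log\ell.
\]
The constants $C$ here and in \eqref{lower} do not depend on $C'$. So the two bounds are incompatible for large $C'$.

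Thus a non-zero polynomial $\sum_{l\in\mathcal I}Q_l(\ba)v^l$ vanishes on $\mathcal P$, where $\mathcal I\subset[0,D_1)$ and all $Q_l$ are non-zero on $V$. Fix a base point $(\ba_0,v_0)$ with $\ba_0\neq0$. The numbers $v_0^l$, $l\in\mathcal I$, are distinct, because $\ell^{-C}\leq|z(\ba_0)|\leq1/D_1$. Define
\[
Q(\ba):=\det\big[Q_l(\ba+i\ba_0)v_0^{il}\big]_{0\leq i<|\mathcal I|,\ l\in\mathcal I}.
\]
The top-degree part of $Q$ is a non-zero Vandermonde determinant times the product of the top-degree parts of the $Q_l$. So $Q\neq0$ and $\deg Q\leq D$. If $(\ba,v)$ is a product of two base points, then the matrix annihilates the vector $(v^l)_{l\in\mathcal I}$, and $Q(\ba)=0$. This proves \eqref{claim}.
\end{proof}

Next, we allow the approximations to involve an arbitrary common shift.

\begin{lemma}\label{shiftLemma}
There is $C_2$ with the following property. Let $2\leq T\leq\log\ell$ be an integer, $g_0\in S^1$, and $x\in\C$ with $|x|\lesssim1$. Suppose that numbers $u_n\in F$, $n\in\calN$, satisfy
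\[
h(u_n)\leq R,\qquad|u_n+x|\sim1,\qquad|g_0\gamma^n-\ang{u_n+x}|\leq\exp(-T^{C_2}R).
\]
Then $|\calN|\leq(\ell^{1/T}TR)^{C_2}$.
\end{lemma}

\begin{proof}
In this proof, $C$ does not depend on $C_2$, which is chosen last. Call an algebraic number \emph{tame} if it has degree at most $T^C$ and height at most $T^CR$. Call a polynomial over the field $F\bar F$ \emph{tame} if it has degree at most $T^C$ and tame coefficients. Call a number \emph{tiny} if its modulus is at most $\exp(-T^{C_2-C}R)$.

The standard height inequalities \cite[Sections 1.5--1.6]{BG} show that resultants, roots, and suitably normalised irreducible factors of tame polynomials are tame. Non-zero tame numbers have modulus between $\exp(-T^CR)$ and $\exp(T^CR)$. In particular, if a non-zero tame polynomial in one variable is tiny at a point, then it has a root at a tiny distance from that point.

Suppose that the lemma fails. By Lemma \ref{detLemma}, applied with $T^C$ and $T^CR$ in place of $T$ and $R$, we reach a contradiction once we find
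\begin{equation}\label{aim}
\begin{gathered}
\text{$t\in\C$, and tame $v_n$ in a common field of degree at most $T^C$,}\\
\text{such that $t\gamma^n/v_n-1$ is tiny for at least $|\calN|/(6T)$ values of $n$.}
\end{gathered}
\end{equation}

The $u_n$ are distinct, since the $\gamma^n$ are $\ell^{-C}$-separated. By pigeonholing the sums of $T$-element subsets, every subset of $\calN$ with at least $3T\ell^{1/T}$ elements contains disjoint non-empty sets $A,A'$ with $|A|=|A'|\leq T$ and equal sums. To such a pair we attach the tame polynomial
\[
H(X,Y):=\prod_{n\in A}(X+u_n)\prod_{n\in A'}(Y+\bar u_n)-\prod_{n\in A'}(X+u_n)\prod_{n\in A}(Y+\bar u_n).
\]
Since $\prod_A\gamma^n=\prod_{A'}\gamma^n$, the value $H(x,\bar x)$ is tiny. Since the $u_n$ are distinct, $H$ does not vanish identically on any line $X=X_0$ or $Y=Y_0$.

Take one such polynomial, and an irreducible factor $Q$ which is tiny at $(x,\bar x)$. It has positive degree in both variables. Join distinct $n,n'\in\calN$ by an edge if $Q(-u_n,-\bar u_{n'})=0$ or $Q(-u_{n'},-\bar u_n)=0$. This graph has degree at most $2T$. So it has an independent set $\calN'$ with $|\calN'|\geq|\calN|/(6T)$, on which $Q(-u_n,-\bar u_n)$ is either always zero or never zero. Let $H$ now be the polynomial attached to a pair $A,A'\subset\calN'$.

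Suppose that $Q$ does not divide $H$. Then their resultants in $Y$ and in $X$ are non-zero and tame, and they are tiny at $x$ and at $\bar x$, respectively. So there are tame numbers $x',y'$ at a tiny distance from $x,\bar x$. Now \eqref{aim} holds with $v_n=(u_n+x')/(\bar u_n+y')$ and $t=g_0$.

Suppose that $Q$ divides $H$, and let $n\in A$. The polynomial $H(-u_n,Y)$ is a non-zero multiple of $\prod_{n'\in A}(Y+\bar u_{n'})$, and has the full degree $\deg_YH$. Hence $Q(-u_n,Y)$ has degree $\deg_YQ$, and has simple roots among the $-\bar u_{n'}$. By independence, its only root is $-\bar u_n$. So $\deg_YQ=1$, and similarly $\deg_XQ=1$. Moreover, $Q(-u_n,-\bar u_n)=0$ for all $n\in\calN'$. Writing $Q=q_{11}XY+q_{10}X+q_{01}Y+q_{00}$, we obtain
\[
Q(x,\bar x)=(q_{11}\bar x+q_{10})(x+u_n)-(q_{11}u_n-q_{01})(\bar x+\bar u_n),\qquad n\in\calN'.
\]
The tame number $v_n:=q_{11}u_n-q_{01}$ is non-zero, as otherwise $Q$ would vanish on the line $X=-u_n$. Dividing by $v_n(\bar x+\bar u_n)$ gives \eqref{aim} with $t=g_0(q_{11}\bar x+q_{10})$.
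\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
We may assume that $\alpha\leq1/2$. Write $\chi=1-\epsilon$ with $\epsilon$ small, and put
\[
T:=\lceil(\log\ell)^{2\epsilon}\rceil,\qquad M':=T^{C_2+1},\qquad R_l:=\lceil\log\ell\rceil(M')^l.
\]
Let $l_0$ be the largest index with $R_{l_0}\leq\ell_\alpha$. Consider a frequency which competes in the definition of $k(n,\ell_\alpha)$, and let $l<l_0$. Split the sum in \eqref{expansion}, truncated after $R_{l+1}$ digits, as $u_n+x$. Here $u_n$ contains the leading term and the nearest $R_l$ digits, and $x$ contains the remaining digits. Then
\[
h(u_n)\lesssim R_l,\qquad|g_0\gamma^n-\ang{u_n+x}|\lesssim\lambda_{\max}^{M'R_l}.
\]
By Lemma \ref{shiftLemma}, a given value of $x$ arises for at most $(C\ell^{1/T}T\ell_\alpha)^{C_2}\leq\exp(\delta k/3)$ times $n$ in the window.

There are at most $R_l^{Cj}$ possible values of $x$ with at most $j$ non-zero digits. This is at most $\exp(\delta k/3)$ for $j=c\delta k/\log R_l$. Also $l_0\leq\exp(\delta k/3)$. So, for all but $\exp(\delta k)$ times $n$, every competing frequency has more than $c\delta k/\log R_l$ non-zero digits in the $l$-th range, for every $l<l_0$. For these times,
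\[
k(n,\ell_\alpha)\geq\sum_{l<l_0}\frac{c\delta k}{\log R_l}\geq\frac{c\delta k}{\log M'}\,\log\frac{\log R_{l_0}}{\log R_0}\geq\frac{c\alpha\delta}{\epsilon}\,k.
\]
This exceeds $k$ if $\epsilon$ is small enough, and the proof is complete.
\end{proof}

\end{document}
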